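\documentclass[reqno, letterpaper, oneside]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand\E{{\mathbb E}}
\renewcommand\Pr{{\mathbb P}}
\newcommand\cC{{\mathcal C}}
\newcommand\cD{{\mathcal D}}
\newcommand\cG{{\mathcal G}}
\newcommand\one{\mathbf 1}
\newcommand\eps{\varepsilon}
\newcommand\gl{\lambda}
\newcommand\dx{\mathrm d}
\newcommand\ip[2]{\langle #1,#2\rangle}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\renewcommand\labelenumi{\textup{(\roman{enumi})}}

\begin{document}
\title{On the critical probability in mean-field percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Nachmias and Peres proposed to define the critical probability of a finite transitive graph as the maximizer of the logarithmic derivative of the susceptibility. Janson and Warnke showed that this works for the complete graph, and left other graphs open. We prove that it works for every finite transitive graph whose critical triangle diagram is bounded, and we determine the order of the logarithmic derivative below, inside and above the critical window. For the hypercube we obtain the asymptotic formula conjectured by Janson and Warnke. The proof also shows that the triangle condition alone forces a giant component of the mean-field order, which answers a question of Borgs, Chayes, van der Hofstad, Slade and Spencer.
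\end{abstract}

\section{Introduction}
Let $G=(V,E)$ be a connected transitive graph with $n$ vertices and degree $m$, and let each edge be open independently with probability $p$. We write $\cC(x)$ for the open cluster of $x$, and
\[
\tau_p(x,y):=\Pr_p(x\leftrightarrow y),\qquad \chi(p):=\E_p|\cC(x)|
\]
for the two-point function and the susceptibility. On a finite graph the phase transition takes place over a window of values of $p$, and it is not obvious how to locate this window.

Borgs, Chayes, van der Hofstad, Slade and Spencer~\cite{BCHSS1} located it by requiring $\chi(p_c)$ to be of order $n^{1/3}$. Under their triangle condition, the standard criterion for mean-field behaviour, they showed that the largest cluster $\cC_1$ has size of order $n^{2/3}$ when $p=p_c(1+O(n^{-1/3}))$. For $p=(1+\eps)p_c$ above this window they proved only upper bounds. They asked whether $|\cC_1|$ can be $o(\eps n)$ there, and expected that a further hypothesis would be needed to exclude this. Van der Hofstad and Nachmias~\cite{vdHN} found the size of the giant under additional random walk conditions, which hold for the hypercube but not for tori of fixed dimension. Inside the window, scaling limits are now known for the hypercube~\cite{BBN} and for high-dimensional tori~\cite{BN}.

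Nachmias and Peres~\cite{NP} proposed a definition with no built-in exponent: the critical probability should maximize $\frac{\dx}{\dx p}\log\chi(p)$. Warnke conjectured that, for mean-field graphs, the inverse of the maximum has the order of the width of the window; see~\cite{JW}. Janson and Warnke~\cite{JW} confirmed both statements for $K_n$. They posed the problem for other graphs, and in particular for the hypercube. We know of no later progress on it. The difficulty lies above the window, where even an asymptotic formula for $\chi$ does not exclude narrow spikes of $\chi'$.

\subsection{Main results}
Our only assumption is that $p_c\in(0,1)$ satisfies, for a constant $\kappa\ge1$ and a vertex $o$,
\begin{equation}\label{T}
\chi(p_c)\ge n^{1/3}/\kappa
\qquad\text{and}\qquad
\sum_{x,y}\tau_{p_c}(o,x)\tau_{p_c}(x,y)\tau_{p_c}(y,o)\le\kappa .
\end{equation}
This is weaker than the triangle condition of~\cite{BCHSS1}, since nothing is required to be small. Throughout, $c$, $C$ and $n_0$ are positive constants that depend only on $\kappa$, and we assume $n\ge n_0$.

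\begin{theorem}[Maximizer of the logarithmic derivative]\label{thm:main}
If \eqref{T} holds, then
\begin{alignat}{2}
\frac{\dx}{\dx p}\log\chi(p)&\le\frac{C}{|p-p_c|+p_cn^{-1/3}}&\qquad&\text{for all }0<p<1,\label{upper}\\
\frac{\dx}{\dx p}\log\chi(p)&\ge\frac{c}{|p-p_c|+p_cn^{-1/3}}&&\text{for all }0<p\le(1+c)p_c.\label{lower}
\end{alignat}
In particular, every maximizer equals $p_c(1+O(n^{-1/3}))$, and the inverse of the maximum is $\Theta(p_cn^{-1/3})$.
\end{theorem}

For $G=K_n$ this recovers \cite[Theorem~1.1]{JW}. The next result shows that the window really ends at distance $\Theta(p_cn^{-1/3})$ above $p_c$, and answers the question from~\cite{BCHSS1}.

\begin{theorem}[Above the critical window]\label{thm:super}
Assume \eqref{T}. Let $p=(1+\eps)p_c$ with $Cn^{-1/3}\le\eps\le c$, and let $\gl:=\eps n^{1/3}$.
\begin{enumerate}
\item We have $c\eps^2n\le\chi(p)\le C\eps^2n$.
\item With probability at least $1-Ce^{-\gl^c}$, we have $c\eps n\le|\cC_1|\le C\eps n$, and at most $J$ clusters have more than $n^{2/3}$ vertices. Here $J\le C$, and $J=1$ if $m\le cn^{1/3}$.
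\item For all $t\ge1$ we have $\Pr_p(t\eps^{-2}\le|\cC(o)|<c\eps n)\le C\eps e^{-t^c}$.
\end{enumerate}
\end{theorem}

For the hypercube we also find the constant, as conjectured in \cite[Section~1.2]{JW}.

\begin{theorem}[Asymptotics for the hypercube]\label{thm:cube}
Let $G=\{0,1\}^m$, and let $p_c$ satisfy $\chi(p_c)=\Theta(n^{1/3})$. If $p=(1+\eps)p_c$ with $\eps\to0$ and $\eps^3n\to\infty$, then
\[
\frac{\dx}{\dx p}\log\chi(p)\sim\frac{2}{p-p_c}.
\]
\end{theorem}

The proofs go as follows. We split $G$ into boundedly many weakly coupled blocks. In each block we grow a cluster, called a core, that meets a typical long critical path from almost any starting point. The triangle condition implies that other large clusters are too sparse to shield themselves from these paths. They therefore touch a core many times, and are absorbed by it. By Russo's formula, it then remains to count the edges between the giants of different blocks.

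\subsection{Remarks on particular graphs}
Condition \eqref{T} holds for complete graphs, hypercubes and Hamming graphs~\cite{BCHSS1,BCHSS2}. By the two-point estimates of Hutchcroft, Michta and Slade~\cite{HMS}, it holds with $p_c=p_c(\mathbb Z^d)$ for tori of dimension $d\ge11$, and for sufficiently spread-out tori with $d>6$. Letting the side length tend to infinity in Theorem~\ref{thm:super}(iii) and \eqref{trunc} below, we obtain on these infinite lattices, for $0<\eps\le c$ and $t\ge1$,
\[
\Pr_p(t\eps^{-2}\le|\cC(o)|<\infty)\le C\eps e^{-t^c},\qquad \E_p\bigl[|\cC(o)|;\,|\cC(o)|<\infty\bigr]\le C/\eps .
\]
Gu, Hutchcroft and Li~\cite{GHL} recently developed a renormalization scheme for the slightly supercritical infinite cluster, and note that the sharp theory of large finite clusters is open. Our exponent $t^c$ is not optimal.

We do not address the uniqueness of the maximizer, or graphs that are not transitive or not mean-field.

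\subsection{Some notation}
We set $\chi_c:=\chi(p_c)$ and write $T$ for the matrix $(\tau_{p_c}(x,y))$. It is the expectation of $\sum_A\one_A\one_A^*$, summed over all clusters $A$, so it is positive semidefinite; its norm is $\chi_c$. For $f:V\to[0,\infty)$ we write $f(A):=\sum_{x\in A}f(x)$ and $|f|:=f(V)$. The number of edges between $A$ and $B$ is $e(A,B)$, and $\partial A$ is the set of adjacent pairs $(a,b)$ with $a\in A$ and $b\notin A$. A superscript $A$ refers to percolation on $G-A$, and $\tau^A$ and $\chi^A$ vanish at vertices of $A$. The distance in the open subgraph is $d(x,y)$, with balls $B(x,r)$. We write $a\asymp b$ if $cb\le a\le Cb$.

All values of $p$ are coupled in the standard way. We use the Harris, BK and tree--graph inequalities freely~\cite{AN,Grimmett}. We also use that, given a cluster $A$, the rest of the configuration is percolation on $G-A$. \emph{Invariant} means invariant under a given transitive group of automorphisms. For invariant $F$ we have the mass-transport identity $\E\sum_{a\in\cC(o)}F(a,\cC(o))=\E[|\cC(o)|F(o,\cC(o))]$.

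\section{Maximizer of the logarithmic derivative}\label{sec:max}
In this section we state the estimates that we need and deduce Theorem~\ref{thm:main} from them. Russo's formula gives
\begin{equation}\label{russo}
(1-p)\chi'(p)=\E_p\sum_{(a,b)\in\partial\cC(o)}\chi_p^{\cC(o)}(b)=\frac1n\,\E_p\sum_{A\ne B}|A||B|\,e(A,B),
\end{equation}
where the last sum is over ordered pairs of clusters.

Call $f$ \emph{admissible} if $0\le f\le(D_1TD_2)(x,\cdot)$ for some vertex $x$ and some invariant stochastic matrices $D_1,D_2$. The next two lemmas do not require $G$ to be connected. They are proved in Appendix~\ref{sec:app}.

\begin{lemma}\label{lem:crit}
Assume \eqref{T}. Then $\chi_c\asymp n^{1/3}$, $mp_c\asymp1$ and $p_c\le1-c$, and the entries of $T^2$ are at most $\kappa$. For $s\le p_c$, $r\ge1$ and admissible $f$,
\begin{gather}
\chi'(s)\asymp m\chi(s)^2,\qquad 1/\chi(s)\asymp m(p_c-s)+n^{-1/3},\label{sub}\\
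\E_{p_c}|B(x,r)|\le Cr,\qquad T(x,y)\le\Pr_{p_c}(d(x,y)\le r)+2\kappa/r^2,\label{ball}\\
\E_s\bigl[|\cC(x)|e^{cf(\cC(x))}\bigr]\le C\chi(s).\label{expmom}
\end{gather}
In particular, $T\one_S\le C|S|^{1/3}$ for every $S\subseteq V$.
\end{lemma}

Fix a constant $\eps_0\in(0,1)$ with $(1+\eps_0)p_c\le1-c$. For $(1+n^{-1/3})p_c\le p<1$ we set
\[
\eps:=\min\{p/p_c-1,\eps_0\},\qquad \ell:=\lceil1/\eps\rceil,\qquad\gl:=\eps n^{1/3}.
\]
An event is \emph{negligible} if its probability is at most $Ce^{-\gl^c}$.

\begin{lemma}\label{lem:sup}
For $k\ge1$, admissible $f$ and $u\ge C\eps|f|$,
\begin{gather}
\E_p[|\cC(x)|\wedge k]\le C(\sqrt k+\eps k),\label{trunc}\\
\tau_p(x,y)\le CT(x,y)+C\eps^2,\qquad\chi(p)\le C\eps^2n,\label{twopt}\\
\Pr_p\bigl(|\cC(x)|\ge\ell^2,\ f(\cC(x))>u\bigr)\le C\eps e^{-c\sqrt u}.\label{density}
\end{gather}
\end{lemma}

\begin{corollary}\label{cor:Z}
Let $Z$ be the number of vertices in clusters of size at least $\ell^2$, and let $D$ be an invariant stochastic matrix.
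\begin{enumerate}
\item We have $\|Z\|_8\le C\eps n$, and $|\cC_1|\le C\eps n$ outside a negligible event.
\item The sum of $\ip{\one_A}{DTD\one_A}$ over clusters with $|A|\ge\ell^2$ has mean at most $C\gl\eps n$. Outside a negligible event, each of its terms is at most $C\gl\eps n$.
\end{enumerate}
\end{corollary}
\begin{proof}
The constant function $\chi_c/n$ is admissible. So \eqref{density} gives $\Pr_p(|\cC(x)|\ge k)\le C\eps\exp(-c\sqrt{k/n^{2/3}})$ for $k\ge C\eps n$, and the bound on $|\cC_1|$ follows. With \eqref{trunc} we also get $\E\sum_{|A|\ge\ell^2}|A|^j\le C(\eps n)^j$ for $1\le j\le8$. Expanding $Z^8$ and conditioning on one cluster at a time gives~(i).

For (ii), write each term as $\sum_{a\in A}(DTD\one_A)(a)$. By \eqref{density}, the summands that exceed $C\gl$ have total mean at most $C\eps ne^{-c\sqrt\gl}$. Now use (i) and Markov's inequality.
\end{proof}

Given a partition of $V$ into \emph{blocks} $U_1,\dots,U_J$, an edge is \emph{inner} if it lies in a block, and \emph{crossing} otherwise. Inner clusters are formed by the open inner edges. A set is \emph{big} if it has at least $k_1:=\gl^{1/5}\ell^2$ vertices, and $H_i$ is the union of the big inner clusters in $U_i$. For $i\ne j$, let $\Delta_{ij}$ be the maximum degree of the bipartite graph between $U_i$ and $U_j$. The following theorem is proved in Section~\ref{sec:above}.

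\begin{theorem}\label{thm:struct}
There is a partition into $J\le C$ blocks such that each vertex meets at most $Cmn^{-1/3}$ crossing edges, $e(U_i,U_j)\ge cn\Delta_{ij}$ for $i\ne j$, and the following hold whenever $\gl$ exceeds a constant $\gl_0$.
\begin{enumerate}
\item Outside a negligible event, each $H_i$ is a single inner cluster of size at least $c\eps n$, and every cluster of size at least $k_1/4$ contains some $H_i$.
\item For $t\ge1$ we have $\Pr_p(t\ell^2\le|\cC(x)|<c\eps n)\le C\eps e^{-t^c}$. The same holds for inner clusters.
\item If $p\le1-n^{-10}$, then $\frac{mp}{1-p}\,\E_p[|\cC(x)|;\,|\cC(x)|<k_1]\le C\ell$.
\item Outside a negligible event, $e(H_i,H_j)\ge c\eps^2e(U_i,U_j)$ for all $i\ne j$.
\item If $p\le(1+c)p_c$, then $p\chi'(p)\ge c\eps n$.
\end{enumerate}
\end{theorem}

Since $G$ is connected, $J>1$ implies $m\ge cn^{1/3}$. We take $\gl_0$ large. Then (i) and \eqref{twopt} give
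\begin{equation}\label{chisup}
\chi(p)\asymp\eps^2n\qquad\text{for }\gl\ge\gl_0.
\end{equation}
Theorem~\ref{thm:super} follows from this, parts (i) and (ii), \eqref{trunc} and Corollary~\ref{cor:Z}.

\subsection{Upper bounds}
\begin{proof}[Proof of \eqref{upper}]
We distinguish three ranges of $p$.

\smallskip\noindent\emph{Case 1: $p\le(1+\gl_0n^{-1/3})p_c$.}
For $p\le p_c$, both \eqref{upper} and \eqref{lower} follow from \eqref{sub}. For larger $p$ we have $\tau_p\le CT+Cn^{-2/3}$ by \eqref{twopt}. Hence \eqref{T} holds at $p$ with a larger constant. Lemma~\ref{lem:crit}, applied at $p$, gives $\chi'(p)/\chi(p)\asymp mn^{1/3}$, which again proves both bounds.

\smallskip\noindent\emph{Case 2: $p>1-n^{-10}$.}
A finite connected transitive graph with $n\ge3$ has no bridge. So an edge can be pivotal only if another edge is closed, and $\chi'(p)\le n^5(1-p)\le1$.

\smallskip\noindent\emph{Case 3: $\gl\ge\gl_0$ and $p\le1-n^{-10}$.}
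By \eqref{chisup} and $\eps p\ge c(p-p_c)$, it suffices to show that $p\chi'(p)\le C\eps n$. Given a cluster $A$, the sum $\sum_B|B|e(A,B)$ has mean at most $m|A|\chi(p)$. By Theorem~\ref{thm:struct}(iii), the pairs in \eqref{russo} that are not both big therefore contribute at most $C\ell\chi(p)\le C\eps n$ to $p\chi'(p)$. It remains to prove that
\begin{equation}\label{goal}
\frac p{1-p}\,\E Y\le C\eps n^2,\qquad\text{where }Y:=\sum_{A\ne B\text{ big}}|A||B|\,e(A,B).
\end{equation}

We first show that negligible events may be discarded. Let $D$ be the transition matrix of simple random walk on $G$. By \eqref{twopt} and Corollary~\ref{cor:Z},
\[
\E\sum_{A\text{ big}}\sum_{B\ne A}e(A,B)^2\le Cm^2\,\E\sum_{A\text{ big}}\bigl(\ip{\one_A}{DTD\one_A}+\eps^2|A|^2\bigr)\le Cm^2\gl^6\ell^2 .
\]
Now $Y$ is at most $Z^2$ times the square root of this double sum, so $\|Y\|_{4/3}\le Cm\gl^3\eps n^2$. Also $mp/(1-p)$ is bounded if $\eps<\eps_0$, and is at most $n^{11}\le C\gl^{33}$ otherwise. By H\"older's inequality, a negligible event contributes $O(\eps n^2)$ to \eqref{goal}.

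For blocks joined by an edge, let $r_{ij}:=\eps^2p\,e(U_i,U_j)$. Then
\begin{equation}\label{rij}
p\Delta_{ij}\le Cr_{ij}\ell^2/n\qquad\text{and}\qquad mp\le C(1+r_{ij}).
\end{equation}
The second bound is clear if $\eps<\eps_0$, and otherwise follows from the first. Call the pair \emph{light} if $r_{ij}<\gl^{1/5}$, and \emph{heavy} otherwise. Let $\cD_{ij}$ be the event that no open edge joins $H_i$ to $H_j$. Given inner edges for which Theorem~\ref{thm:struct}(iv) holds, it has probability at most $e^{-cr_{ij}}$.

Let $\cG$ be the event that the conclusions of (i) and (iv) hold, that $|\cC_1|\le C\eps n$, and that $\cD_{ij}$ fails for all heavy pairs. Its complement is negligible. If there is no light pair, in particular if $J=1$, then $Y=0$ on $\cG$ and we are done. Otherwise $mp\le C\gl^{1/5}$ and $m\ge cn^{1/3}$, so $p\le1/2$. It then suffices to show that $p\,\E[N;\cG]\le C\ell$, where $N$ counts the edges between distinct big clusters.

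Call $v\in U_i$ \emph{foreign} if $\cC(v)$ is big and disjoint from $H_i$. On $\cG$, an edge counted by $N$ with no foreign end joins two blocks for which $\cD_{ij}$ holds. There are at most $C\eps n\Delta_{ij}\le C\ell r_{ij}/p$ such edges between $U_i$ and $U_j$. They contribute at most $C\ell r_{ij}e^{-cr_{ij}}\le C\ell$.

Whether $v$ is foreign is determined by $\cC(v)$ and its open edges. Given these, a neighbour outside $\cC(v)$ lies in a big cluster with probability at most $C\eps$. Writing $F$ for the number of foreign vertices, it is thus enough to prove that
\begin{equation}\label{foreign}
mp\,\E F\le C\ell^2 .
\end{equation}
As $F\le Z$, we may again restrict to $\cG$. Then a foreign vertex $v$ is reached from $H:=\bigcup_iH_i$ by a chain of distinct inner clusters $I_1,\dots,I_g\ni v$ that are not big, linked by $g$ open crossing edges. The cluster $\cC(v)$ contains the set $H_j$ where the chain starts, but not the set $H_i$ of the block of $v$. Hence one of the $g$ edges joins two blocks $U_a,U_b$ for which $\cD_{ab}$ holds, and this pair is light.

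Condition on $H$, with $|H|\le C\eps n$, and on $I_1,\dots,I_{h-1}$. The remaining inner edges form a percolation conditioned on a decreasing event. By Harris's inequality and \eqref{trunc}, for any starting vertex of $I_h$ and any $k\ge\ell^2$, the conditional mean of $|I_h|\wedge k$ is at most $C\eps k$. Take $k=k_1$. Each step of the chain then multiplies the expected count by at most $Cmpn^{-1/3}\eps k_1\le C\gl^{-3/5}$. A step between a light pair multiplies it by at most $C\gl^{2/5}\ell^3/n$, by \eqref{rij}. Chains with $g\ge2$ thus contribute at most
\[
C\gl^{1/5}\cdot\eps n\cdot\frac{\gl^{2/5}\ell^3}{n}\sum_{g\ge2}g\,(C\gl^{-3/5})^{g-1}\le C\ell^2
\]
to \eqref{foreign}.

Finally, consider $g=1$ with $I_1\subseteq U_i$ attached to $H_j$, and put $r=r_{ij}$. The event $\cD_{ij}$ does not involve the edge of the chain. So clusters with $|I_1|\le(1+r)\ell^2$ contribute at most $Cmp\cdot\eps n\cdot p\Delta_{ij}\cdot(1+r)\ell\cdot e^{-cr}$. For larger $I_1$ we drop all conditioning, and use Theorem~\ref{thm:struct}(ii) and the independence of the two blocks. This gives at most $Cmp\cdot\eps n\cdot p\Delta_{ij}\cdot\ell e^{-r^c}$. Both bounds are $O(\ell^2)$ by \eqref{rij}, and \eqref{foreign} follows.
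\end{proof}

\subsection{Lower bound}
\begin{proof}[Proof of \eqref{lower}]
Case~1 above covers $p\le(1+\gl_0n^{-1/3})p_c$. For larger $p\le(1+c)p_c$, Theorem~\ref{thm:struct}(v) and \eqref{twopt} give $\chi'(p)/\chi(p)\ge c/(\eps p_c)$.
\end{proof}

\section{Above the critical window}\label{sec:above}
In this section we prove Theorem~\ref{thm:struct}. We start with a sprinkling inequality. It is a form of an argument of Hutchcroft~\cite{Htrans}; see also Diskin, Easo, Radhakrishnan, Sudakov and Tassion~\cite[Section~2]{DERST}.

\begin{lemma}\label{lem:touch}
Let $\cC'(y)$ be the cluster of $y$ in the coupled percolation with edge probabilities $p_e\le p$. Let $\Phi$ be the sum of $\theta_e:=\log\frac{1-p_e}{1-p}\ge p-p_e$ over the edges between the $p$-cluster $\cC(x)$ and $\cC'(y)$. Then
\[
\E\bigl[e^{\Phi}-1;\ y\notin\cC(x)\bigr]\le\tau_p(x,y).
\]
\end{lemma}
\begin{proof}
Condition on $\cC'(y)\not\ni x$ and on the $p$-cluster $A$ of $x$ in $G-\cC'(y)$. Then $y\notin\cC(x)$ exactly when all edges between these two sets are $p$-closed, and in that case $\cC(x)=A$. Each such edge is $p$-closed independently with probability $e^{-\theta_e}$. Hence $\E[e^\Phi;\,y\notin\cC(x)]\le1$.
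\end{proof}

\subsection{Blocks}
The giant need not be unique, as two complete graphs joined by a perfect matching show. For giants of linear size, Easo and Hutchcroft~\cite{EH} identified weakly coupled blocks as the only obstruction. We need a near-critical decomposition of this kind.

Consider an invariant partition in which each vertex meets $wm$ crossing edges. Let $U$ be the block of $o$, and let $\sigma:=\sum_{y\notin U}T(o,y)/\chi_c$. Write $\chi_U$ for the susceptibility of $G[U]$. Splitting a path at its first crossing edge gives
\begin{equation}\label{simon}
1/\chi_U(s)\le1/\chi(s)+swm .
\end{equation}

\begin{lemma}\label{lem:cross}
We have $\sigma\ge c\min\{1,w\chi_c\}$.
\end{lemma}
\begin{proof}
We may assume $\sigma\le1/2$ and $w>0$. Let $s:=(1-w/2)p_c$ and $\xi:=\chi_U(s)$. By \eqref{simon} and \eqref{sub} we have $w\xi\ge c\min\{1,w\chi_c\}$, so it suffices to show that $\sigma\ge cw\xi$.

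Let $A$ be the $p_c$-cluster of $o$, and let $\xi^A(b)$ be the mean size of the inner $s$-cluster of $b$ in $G-A$. Apply Lemma~\ref{lem:touch} at $p=p_c$, with $p_e=s$ on inner edges and $p_e=0$ on crossing edges. Summing over $y\notin U$ gives
\begin{equation}\label{flux}
\E\sum_{(a,b)\in\partial A,\ b\notin U}\theta_{ab}\,\xi^A(b)\le\sigma\chi_c .
\end{equation}
Put $g(a):=1+s\sum_b\xi^A(b)\le C\xi$, where $b$ runs over the inner neighbours of $a$. Then \eqref{flux} implies $\E\,g(A\setminus U)\le3\sigma\chi_c/w$. Splitting an inner path at its last visit to $A$ gives
\[
\xi\le\xi^A(b)+\sum_{a\in A\setminus U}T(b,a)g(a)\qquad(b\notin U).
\]
Multiply this by $p_c$ times the number of crossing edges from $b$ to $A$, sum over $b\notin U$, and take expectations. With $D$ the transition matrix of the crossing edges, we get
\[
cw\chi_c\,\xi\le\sigma\chi_c+Cw\,\E\sum_{a\in A\setminus U}g(a)\,(TD\one_A)(a).
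\]
Mass transport and \eqref{expmom} give $\E\sum_{a\in A}(TD\one_A)(a)^2\le C\chi_c$. By Cauchy--Schwarz, $cw\xi\le\sigma+C\sqrt{\sigma w\xi}$, and hence $\sigma\ge cw\xi$.
\end{proof}

Fix a small constant $\delta>0$. Call $G$ \emph{irreducible} if
\begin{equation}\label{irr}
\ip{\one_S}{T\one_{S^c}}\ge\delta\chi_c|S||S^c|/n\qquad\text{for all }S\subseteq V .
\end{equation}

\begin{lemma}\label{lem:blocks}
There is an $\mathrm{Aut}(G)$-invariant partition into $J\le C$ blocks such that each $G[U_i]$ is irreducible and satisfies \eqref{T} with the same $p_c$ and $\kappa$. Each vertex meets at most $Cmn^{-1/3}$ crossing edges, and $e(U_i,U_j)\ge cn\Delta_{ij}$.
\end{lemma}
\begin{proof}
Suppose that $S$ violates \eqref{irr}. Let $g$ be a uniform element of a transitive group of automorphisms, and define the invariant pseudometric
\[
\rho(x,y):=\frac{n^2}{2|S||S^c|}\,\Pr(\text{exactly one of }gx,gy\text{ lies in }S).
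\]
The average of $\rho(x,\cdot)$ over $V$ is $1$. Its average under $P(x,\cdot)$, where $P:=T/\chi_c$, is less than $\delta$, so its average under $P^3(x,\cdot)$ is less than $3\delta$. The entries of $P^3$ are at most $\kappa^4/n$. Hence $\rho$-balls of radius $6\delta$ have at least $n/(2\kappa^4)$ vertices.

Join $x$ and $y$ if $\rho(x,y)\le1/(10\kappa^4)$. On a shortest path in this auxiliary graph, vertices three or more steps apart have disjoint neighbourhoods, so the path has length less than $6\kappa^4$. Thus the components have $\rho$-diameter less than $1$. They form an invariant partition into at least two blocks, and $\sigma\le10\kappa^4\delta$ by Markov's inequality.

For small $\delta$, Lemma~\ref{lem:cross} gives $p_cwm\chi_c\le1/10$, and then $\chi_U(p_c)\ge\chi_c/1.1$ by \eqref{simon}. In passing from $G$ to $G[U]$, the ratio $\chi(p_c)/n^{1/3}$ therefore grows by a factor at least $2^{1/3}/1.1>1$. The triangle sum does not increase, so \eqref{T} is preserved.

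If $G[U]$ is not irreducible, we repeat the argument with the stabilizer of $U$, and carry the result to the other blocks by automorphisms. The ratio stays bounded by Lemma~\ref{lem:crit}, so the process stops after $O(1)$ rounds. Each round multiplies the number of blocks by $O(1)$ and adds $O(mn^{-1/3})$ crossing edges at each vertex. Finally, the subgroup fixing every block has orbits of size at least $n/J!$, so $e(U_i,U_j)\ge\Delta_{ij}n/J!$.
\end{proof}

\subsection{Cores}\label{sec:cores}
In this subsection $G$ is irreducible and $\gl\ge\gl_0$.

For $x\in V$, choose a pair $(\omega,z)$ with probability $\Pr_{p_c}(\omega)\one\{x\leftrightarrow z\text{ in }\omega\}/\chi_c$. Let $\gamma_x$ be a uniformly chosen shortest open path from $x$ to $z$ in $\omega$, and let $|\gamma_x|$ be its number of vertices. For $K\subseteq V$ define
\[
\psi_K(x):=\Pr(\gamma_x\cap K\ne\emptyset),\qquad X(K):=\{x:\psi_K(x)<1/2\}.
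\]
By the BK inequality, $\gamma_x$ visits $b$ and then $b'$ with probability at most $T(x,b)T(b,b')$. Together with \eqref{ball}, this gives
\begin{equation}\label{path}
\Pr(|\gamma_x|\le\eta\chi_c)\le C\eta\quad(\eta>0),\qquad \E\ip{\one_{\gamma_x}}{T^2\one_{\gamma_x}}\le2\kappa\chi_c .
\end{equation}

Let $K_s$ be the $s$-cluster of a fixed vertex. This is a Markov process in $s$: each $(a,b)\in\partial K_s$ opens at rate $1/(1-s)$, and adds an independent $s$-cluster of $b$ in $G-K_s$. The next bound is in the spirit of the differential inequality of Duminil-Copin and Tassion~\cite{DCT}.

\begin{lemma}\label{lem:rate}
Let $s\ge p_c$ and $K_s=K$, and let $\nu\ge0$ be a nonzero function that vanishes on $K$. Then the process hits the support of $\nu$ at rate at least $\ip{\nu}{\psi_K}^2/(p_c\ip{\nu}{T^2\nu})$.
\end{lemma}
\begin{proof}
The rate is at least $R:=\sum_{(a,b)\in\partial K}\Pr^K_{p_c}(b\leftrightarrow\operatorname{supp}\nu)$. In $p_c$-percolation on $G$, let $N_z$ be the $\nu$-mass of the vertices joined to $z$ by an open self-avoiding path that visits $K$. Then $\sum_z\E N_z\ge\chi_c\ip\nu{\psi_K}$. The tree--graph inequality gives $\sum_z\E N_z^2\le\chi_c\ip\nu{T^2\nu}$. Splitting the path where it first enters $K$ gives $\sum_z\Pr(N_z>0)\le p_cR\chi_c$. Now apply Cauchy--Schwarz.
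\end{proof}

\begin{lemma}\label{lem:cover}
Let $\mu$ be a probability vector with $\ip\mu{T^2\mu}\le\Lambda n^{-1/3}$. Let $s\ge p_c$ and $s':=s+\eps p_c/6\le p$. Given $K_s=K$ with $\mu(X(K))\le1/2$, we have $\mu(K_{s'})\ge c'\eps$ with probability at least $1-e^{-c'\gl}$, where $c'=c'(\kappa,\Lambda)>0$.
\end{lemma}
\begin{proof}
Here constants may depend on $\Lambda$. Let $f:=n^{1/3}\mu\one_{X(K)^c}$, so that $n^{1/3}/2\le|f|\le n^{1/3}$. Let $\nu$ be an independent Poisson process on $V$ with intensity $f$. For $u\in[s,s']$, let $\mathcal A_u$ be the event that $\nu(K_u)=0$ and $f(K_u)\le|f|/2$. These events decrease with $u$.

Given $K_u$ and $\mathcal A_u$, the process $\nu$ is Poisson with intensity $f\one_{K_u^c}$. So $\ip\nu{\psi_{K_u}}$ has mean at least $|f|/4$, and $\ip\nu{T^2\nu}$ has mean at most $(\kappa+\Lambda)n^{1/3}$. By Lemma~\ref{lem:rate} and Cauchy--Schwarz, the mean hitting rate is at least $cn^{1/3}/p_c$. Hence
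\[
\E\bigl[e^{-f(K_{s'})};\ f(K_{s'})\le|f|/2\bigr]=\Pr(\mathcal A_{s'})\le e^{-c\gl},
\]
and Markov's inequality completes the proof.
\end{proof}

Let $q:=(1+\eps/3)p_c$. A \emph{core} is a $q$-cluster $K$ with $|K|\ge c_0\eps n$ and $|X(K)|\le ne^{-\gl^{1/3}}$, where $c_0$ is a small constant. By \eqref{trunc}, the expected number of cores is at most $C$.

\begin{lemma}\label{lem:core}
Outside a negligible event there is a core. For each $\mu$ as in Lemma~\ref{lem:cover} with $\Lambda\le C$, outside a negligible event the $p$-cluster of every core has $\mu$-mass at least $c\eps$.
\end{lemma}
\begin{proof}
Let $\alpha:=\gl^{-1/22}$, $\beta:=\alpha^{1/5}$ and $k:=\lceil\beta n^{2/3}\rceil$.

\smallskip\noindent\emph{Step 1: a large critical cluster.}
By \eqref{trunc} with $\eps=n^{-1/3}$, we have $\E_{p_c}[|\cC(x)|\wedge k]\le C_0\sqrt k$ for a constant $C_0$. Choose $s\le p_c$ with $\xi:=\chi(s)=4C_0\sqrt k$. Reveal the $s$-clusters of independent uniform vertices, one at a time. Suppose that the first $i\le n/(8\xi^2)$ of them all have size less than $k$. By Harris's inequality, their union $W$ has conditional mean size at most $i\xi$. So $|W|\le n/(4\xi)$ with conditional probability at least $1/2$.

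In that case, the size of the cluster of a uniform vertex in $G-W$ has mean at least $\xi-|W|\xi^2/n\ge3\xi/4$. At most $\xi/4$ of this comes from sizes below $k$, and the second moment is at most $\xi^3$. So the size is at least $k$ with probability at least $1/(4\xi)$. It follows that the probability that no $p_c$-cluster has size at least $k$ is at most $e^{-cn/\xi^3}$, which is negligible.

Call a $p_c$-cluster $K$ a \emph{seed} if $|K|\ge k$ and $\ip{\one_K}{T\one_K}\le|K|/\beta$. By \eqref{expmom} and Jensen's inequality,
\[
\E_{p_c}\sum_K|K|^2\exp\bigl(c\ip{\one_K}{T\one_K}/|K|\bigr)\le Cn^{4/3}.
\]
Hence a seed exists outside a negligible event, and the expected number of seeds is at most $C\beta^{-2}$. By a union bound, it suffices to show the following: given that $K_{p_c}$ is a seed, $K_q$ is a core outside a negligible event.

\smallskip\noindent\emph{Step 2: spreading.}
Let $S_s:=\{x:\psi_{K_s}(x)\ge\alpha\}$. By transitivity and \eqref{path}, $\sum_x\E|\gamma_x\cap K|\ge c\chi_c|K|$ for every $K$. Also $\sum_x\E|\gamma_x\cap K|^2\le2\chi_c\ip{\one_K}{T\one_K}$. For a seed, Cauchy--Schwarz gives $|\psi_K|\ge c\beta^2n$. Thus $|S_{p_c}|\ge\sqrt\alpha\,n$.

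Let $Q(x,S):=\E[|\gamma_x\cap S|/|\gamma_x|]$. Take $x$ uniform, let $z$ be the other end of $\gamma_x$, and let $b$ be uniform on $\gamma_x$. Then $b$ is uniform on $V$, and $(x,b)$ and $(z,b)$ have the same law. Hence $\Pr(x\notin S,z\in S)\le2\Pr(x\notin S,b\in S)$, and \eqref{irr} yields
\begin{equation}\label{Qexp}
\sum_{x\notin S}Q(x,S)\ge\delta|S||S^c|/(2n).
\end{equation}

Now increase the parameter from $s$ to $s':=s+\alpha\eps p_c$, and write $S=S_s$. Consider the paths $\gamma$ with $|\gamma\cap S|\ge\alpha^3\chi_c$ and $\ip{\one_\gamma}{T^2\one_\gamma}\le\chi_c/\alpha^2$. By Lemma~\ref{lem:rate}, each of them is missed by $K_{s'}$ with probability at most $\exp(-\alpha^{11}\eps\chi_c)\le e^{-c\sqrt\gl}$. By \eqref{path}, $\gamma_x$ is such a path with probability at least $Q(x,S)-\alpha-C\alpha^2$. So by Markov's inequality, outside a negligible event,
\begin{equation}\label{spread}
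\psi_{K_{s'}}(x)\ge Q(x,S)-2\alpha\qquad\text{for all but }ne^{-\gl^{1/3}}\text{ vertices }x .
\end{equation}
With \eqref{Qexp}, this gives $|S_{s'}\setminus S|\ge\delta|S||S^c|/(2n)-4\alpha n$.

Fix a small constant $\eta>0$. As long as $|S^c|\ge\eta n$, each step multiplies $|S|$ by at least $1+\delta\eta/4$. So $|S^c|<\eta n$ after $O(\log\gl)$ steps. Then \eqref{path} and Lemma~\ref{lem:crit} give, for every $x$,
\[
Q(x,S^c)\le C\eta^{1/6}+\frac{(T\one_{S^c})(x)}{\eta^{1/6}\chi_c}\le C\eta^{1/6}\le\frac14 .
\]
After one more step, \eqref{spread} gives $|X(K_s)|\le ne^{-\gl^{1/3}}$. At this point we still have $s\le(1+\eps/6)p_c$.

\smallskip\noindent\emph{Step 3: volume.}
Lemma~\ref{lem:cover}, with $\mu$ uniform, now shows that $K_q$ is a core outside a negligible event. For the second assertion, transitivity gives $\E\sum_K\mu(X(K))\le Ce^{-\gl^{1/3}}$, where the sum is over cores. So outside a negligible event all cores have $\mu(X(K))\le1/2$. Apply Lemma~\ref{lem:cover} at $s=q$, with a union bound over the cores.
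\end{proof}

\subsection{Absorption of large clusters}
We return to a general $G$, with the partition of Lemma~\ref{lem:blocks}. The cores of a block $U$, and their sets $X(K)\subseteq U$, are defined in $G[U]$. Call a $p$-cluster \emph{principal} if it contains all cores of some block that has a core. Let $L:=m\log\frac1{1-p}$, and note that $L\ge mp\ge c$.

\begin{lemma}\label{lem:absorb}
For $\gl\ge\gl_0$ and $t\ge1$,
\[
\Pr\bigl(|\cC(x)|\ge t\ell^2,\ \cC(x)\text{ is not principal}\bigr)\le C\eps\bigl(\one_{\{\eps<\eps_0\}}e^{-ct^{1/6}}+e^{-cLt^{2/3}}+e^{-\gl^c}\bigr).
\]
\end{lemma}
\begin{proof}
Fix a constant $\eta>0$ with $\chi_U(p_c)/\chi_c\ge8J\eta$. Let $h(A):=C_1(|A|/\ell^2)^{1/3}$, where $C_1$ is a large constant. Call $a\in A$ \emph{crowded} if $(T\one_A)(a)>h(A)$. Call $A$ \emph{diffuse} if the sum of $(T\one_A)(a)$ over crowded $a$ is at most $\eta|A|$.

\smallskip\noindent\emph{Step 1: large clusters are diffuse.}
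If $\eps=\eps_0$, then every set is diffuse by Lemma~\ref{lem:crit}. Otherwise let $f(y):=\Pr_{p_c}(d(x,y)\le t^{1/3}\ell)$. This function is admissible. By \eqref{ball} we have $\eps|f|\le Ct^{1/3}$, and $(T\one_A)(x)\le f(A)+4\kappa t^{1/3}$ when $|A|<2t\ell^2$. For $A=\cC(x)$, Markov's inequality, mass transport and \eqref{density} give
\begin{align*}
&\Pr(t\ell^2\le|A|<2t\ell^2,\ A\text{ is not diffuse})\\
&\qquad\le\eta^{-1}\E\bigl[(T\one_A)(x);\ x\text{ is crowded},\ t\ell^2\le|A|<2t\ell^2\bigr]\le C\eps e^{-ct^{1/6}} .
\end{align*}
Summing over $t,2t,4t,\dots$ gives the first term in the lemma.

\smallskip\noindent\emph{Step 2: diffuse clusters touch the cores.}
Let $A=\cC(x)$. For a vertex $y$ in a block $U$, let $K$ be its inner $q$-cluster. Let $\mathcal S_y$ be the event that $A$ is diffuse, $|A|\ge t\ell^2$, $K$ is a core disjoint from $A$, and
\[
|(A\cap U)\setminus X(K)|\ge|A|/(2J).
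\]
Condition on $A$ and on the $q$-cluster of $y$ with its open edges, and suppose that $\mathcal S_y$ holds. For $q\le s\le p$, the $s$-cluster $K_s\supseteq K$ of $y$ evolves as in Section~\ref{sec:cores}, in the graph $G-A$. Let $g(s)$ be the conditional mean of $e(A,K_s)$. Then
\[
g'(s)\ge\E W(K_s),\qquad\text{where }W(K'):=\sum_{(a,b)\in\partial A}\ \sum_{(a',b')\in\partial K'}\tau_{p_c}^{A\cup K'}(b,b').
\]

Fix $K'\supseteq K$ disjoint from $A$. In an independent $p_c$-percolation on $G$, count the pairs $(v,z)\in A\times V$ that are joined by an open self-avoiding path visiting $K'$. By the definition of $X(K)$, the mean count is at least $\chi_U(p_c)|A|/(4J)\ge2\eta|A|\chi_c$. On such a path, let $a'$ be the first vertex in $K'$, and let $a$ be the last vertex in $A$ before $a'$. By the BK inequality, paths with $a$ crowded contribute at most $\eta|A|\chi_c$. The others contribute at most $h(A)\bigl(p_c\,e(A,K')+p_c^2W(K')\bigr)\chi_c$. Therefore
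\[
p_c\,g(s)+p_c^2\,g'(s)\ge\eta|A|/h(A)\ge c\ell^2t^{2/3}.
\]
Since $g$ is increasing, integrating up to $q':=(1+2\eps/3)p_c$ gives $g(q')\ge cm\ell t^{2/3}$.

Apply Lemma~\ref{lem:touch} with all $p_e=q'$. By convexity, $\theta_e\ge(1-q'/p)L/m\ge c\eps L/m$. So $\Phi$ has conditional mean at least $cLt^{2/3}$, and Jensen's inequality gives
\[
\bigl(e^{cLt^{2/3}}-1\bigr)\Pr(\mathcal S_y)\le\tau_p(x,y).
\]
If $\mathcal S_y$ holds for one $y$, then it holds for at least $c\eps n$ of them. Summing over $y$ and using \eqref{twopt}, we get $\Pr(\bigcup_y\mathcal S_y)\le C\eps e^{-cLt^{2/3}}$.

\smallskip\noindent\emph{Step 3: the exceptional sets.}
Given a core $K$, the edges that do not meet $K$ are unexplored. By \eqref{trunc}, the expected number of vertices of $X(K)$ in $p$-clusters of size at least $\ell^2$ that are disjoint from $K$ is at most $C\eps|X(K)|\le C\ell^2\gl^3e^{-c\gl^{1/3}}$. Let $\mathcal B$ be the event that this number exceeds $\ell^2/(2J)$ for some core, or that some block has no core. Then $\mathcal B$ is negligible and invariant. By Corollary~\ref{cor:Z},
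\[
\Pr(|\cC(x)|\ge\ell^2,\ \mathcal B)=\E[Z;\mathcal B]/n\le C\eps e^{-\gl^c}.
\]
Suppose that $\mathcal B$ fails, and that $A=\cC(x)$ is diffuse, not principal, and of size at least $t\ell^2$. Some block has $|A\cap U|\ge|A|/J$, and one of its cores is disjoint from $A$. So some $\mathcal S_y$ holds. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:struct}]
We apply Lemma~\ref{lem:absorb} to $G$, and also to each $G[U_i]$ with the trivial partition.

(i): Take $t=\gl^{1/5}/4$. A first moment bound shows that, outside a negligible event, every cluster of $G$ or of $G[U_i]$ of size at least $k_1/4$ is principal. Each $G[U_i]$ has at most one principal cluster, and outside a negligible event it has a core. This proves (i).

(ii): Principal clusters have size at least $c\eps n$, and we may assume $t\le\gl^3$. So (ii) follows from Lemma~\ref{lem:absorb}.

(iii): For $\eps<\eps_0$ this follows from (ii) and \eqref{trunc}. Let $\eps=\eps_0$, and note that $mp/(1-p)\le\min\{Le^L,n^{11}\}$. For a large constant $k_0$, Lemma~\ref{lem:absorb} gives
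\[
\E[|\cC(x)|;\ k_0\le|\cC(x)|<k_1]\le Ce^{-2L}+Cne^{-\gl^c},
\]
which is small enough. It remains to see that $\Pr(|\cC(x)|<k_0)\le C(1-p)/(mp)$. If $m<4k_0$, fix a tree with $k_0$ edges containing $x$. One of its edges must be closed, which has probability at most $k_0(1-p)$. If $m\ge4k_0$, split the edges at $x$ evenly into $k_0$ groups. One group must be entirely closed, which has probability at most $k_0(1-p)^{\lfloor m/k_0\rfloor}$.

(iv): Let $\mu_1$ be the probability vector on $U_j$ proportional to the number of neighbours in $U_i$. Then $\mu_1\le C/n$, so $\ip{\mu_1}{T^2\mu_1}\le Cn^{-1/3}$. The matrix $T$ dominates the corresponding matrix of each block, so Lemma~\ref{lem:core} applies. It gives $e(U_i,H_j)\ge c\eps\,e(U_i,U_j)$ outside a negligible event.

Next let $\mu_2$ be the probability vector on $U_i$ proportional to the number of neighbours in $H_j$. The images under $\mathrm{Aut}(G)$ of the edges between $U_i$ and $U_j$ form a regular graph of degree at most $J\Delta_{ij}$. If $D$ is its transition matrix, then $\mu_2\le CD\one_{H_j}/(\eps n)$. By (i) and Corollary~\ref{cor:Z}, outside a negligible event,
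\[
\ip{\mu_2}{T^2\mu_2}\le\chi_c\ip{\mu_2}{T\mu_2}\le C\chi_c\gl/(\eps n)\le Cn^{-1/3}.
\]
Since $\mu_2$ is independent of the edges inside $U_i$, Lemma~\ref{lem:core} gives $\mu_2(H_i)\ge c\eps$ outside a negligible event. This proves (iv).

(v): Let $U$ be the block of $o$ and let $A=\cC(o)$. By Lemma~\ref{lem:core}, Corollary~\ref{cor:Z} and transitivity, with probability at least $c\eps$ the vertex $o$ lies in a core $K$ and $|A|\le C\eps n\le|U|/4$. For $x\in U\setminus(A\cup X(K))$, splitting a path where it first enters $A$ gives
\[
\chi_U(p_c)/2\le p_c\chi_c\sum_{(a,b)\in\partial A}\tau^A_{p_c}(x,b).
\]
Summing over $x$ yields $p\sum_{(a,b)\in\partial A}\chi_p^A(b)\ge cn$. Now (v) follows from \eqref{russo}.
\end{proof}

\section{Asymptotics for the hypercube}
In this section we prove Theorem~\ref{thm:cube}. A one-sided bound on $\chi''$ will allow us to differentiate the known asymptotic formula for $\chi$.

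\begin{lemma}\label{lem:second}
If $J=1$, $\gl\ge\gl_0$ and $\eps<\eps_0$, then $\chi''(p)\le Cm^2n$.
\end{lemma}
\begin{proof}
Differentiate the last expression in \eqref{russo}, by considering the effect of merging two clusters, and drop the negative terms. This gives
\[
(1-p)\frac{\dx}{\dx p}\bigl((1-p)\chi'(p)\bigr)\le\frac2n\,\E\sum_{A,I,B}|A|\,e(A,I)\,e(I,B)\,|B|,
\]
where the three clusters are distinct. As $\chi'(p)\le Cm\eps n$, it suffices to bound the expectation by $Cm^2n^2$. Conditioning on the larger of two clusters, and using \eqref{trunc} and Theorem~\ref{thm:struct}(ii), we get for all $a,b$ that
\begin{equation}\label{pair}
\E\bigl[|\cC(a)||\cC(b)|;\ \cC(a)\ne\cC(b),\text{ neither is big}\bigr]\le C\ell^2 .
\end{equation}
For the terms in which neither $A$ nor $B$ is big, we condition on $A$ and $B$, and bound by $\tau_p$ the probability that a neighbour of $A$ is joined to a neighbour of $B$. For the terms in which neither $I$ nor $B$ is big, we condition on $I$ and $B$. In both cases \eqref{pair} gives at most $Cm^2n\chi(p)\ell^2\le Cm^2n^2$.

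By symmetry, it remains to treat the terms in which $A$ and at least one of $I,B$ are big. Let $\phi(A)$ be the probability that $G-A$ has a cluster of size at least $k_1/4$. Suppose that $\cC(b)$ is big. From a spanning tree of it we can cut a subtree of size at least $k_1/4$, leaving $b$ in a tree of size at least $k_1/2$; see the proof of Lemma~\ref{lem:mom}. So $\Pr^A(\cC(b)\text{ is big})\le C\eps\phi(A)$ by the BK inequality. Cauchy--Schwarz and Corollary~\ref{cor:Z} then give $\E^A[|\cC(b)|;\ \cC(b)\text{ is big}]\le C\eps^2n\sqrt{\phi(A)}$. The remaining terms thus contribute at most
\[
Cm^2(\eps^2n)^2\,\E\sum_{A\text{ big}}|A|^2\sqrt{\phi(A)}\le Cm^2\eps^6n^4e^{-\gl^c}\le Cm^2n^2,
\]
where we used Theorem~\ref{thm:struct}(i), Corollary~\ref{cor:Z} and Cauchy--Schwarz.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
By~\cite{BCHSS2}, the hypercube satisfies \eqref{T} at the point where $\chi=bn^{1/3}$, for a small constant $b>0$. By \eqref{sub} and \eqref{chisup}, the given $p_c$ differs from this point by a factor $1+O(n^{-1/3})$. So we may assume that they are equal. Also $J=1$, since $m=\log_2n$.

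Let $g(\eps):=\chi((1+\eps)p_c)$. Van der Hofstad and Nachmias \cite[Theorem~1.1]{vdHN} proved that $g(\eps)\sim4\eps^2n$ whenever $\eps\to0$ and $\eps^3n\to\infty$. Lemma~\ref{lem:second} gives $g''\le Cn$ in this range. Hence, for fixed $\eta\in(0,1/2)$,
\[
g(\eps\pm\eta\eps)\le g(\eps)\pm\eta\eps g'(\eps)+C\eta^2\eps^2n .
\]
These two inequalities give $g'(\eps)=(8+O(\eta)+o(1))\eps n$. Letting $\eta\to0$, we obtain $g'(\eps)/g(\eps)\sim2/\eps$.
\end{proof}

\appendix
\section{Simple consequences of the triangle condition}\label{sec:app}
In this appendix we prove Lemmas~\ref{lem:crit} and~\ref{lem:sup}. Apart from \eqref{expmom} and \eqref{density}, these estimates are essentially known~\cite{AN,BCHSS1,KN,Htri}. We give proofs because \eqref{T} has no small parameter.

Since $T$ is positive semidefinite, the entries of $T^3$ are at most $\kappa$. So are those of $T^2$, as $T(x,x)=1$. Also $\chi_c^3\le\operatorname{tr}T^3\le\kappa n$. An entry $M(x,y)$ of an invariant matrix equals $\operatorname{tr}(M\Pi^*)/n$, where $\Pi$ is the invariant stochastic matrix supported on the orbit of $(x,y)$. Invariant stochastic matrices are doubly stochastic, and so have norm $1$. H\"older's inequality for Schatten norms therefore shows that every admissible $f$ satisfies
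\begin{equation}\label{adm}
f\le1,\qquad\ip f{Tf}\le\kappa,\qquad T^2f\le\kappa .
\end{equation}

The first half of the next proof adapts Hutchcroft's universal tightness argument~\cite{Hpower}.

\begin{lemma}\label{lem:mom}
Let $R\ge1$, and suppose that $\bar T(x,y):=\Pr_p(d(x,y)\le2R)$ satisfies $\bar T\le CT$ entrywise. Let $\bar\chi$ be the row sum of $\bar T$. For admissible $f$ and $B=B(x,R)$ we have $\E_p[|B|e^{cf(B)}]\le C\bar\chi$.
\end{lemma}
\begin{proof}
Let $\mathcal A$ be the event that some open tree of diameter at most $2R$ has $f$-weight at least $u$. Then $\Pr(\mathcal A)\le\ip f{\bar Tf}/u^2\le1/2$ for a large constant $u$.

In a rooted tree of weight at least $3u$, take a deepest vertex whose strict descendants have weight at least $u$. Some of its branches have total weight in $[u,2u]$, and we cut them off. Doing this $i$ times in a breadth-first tree of $B$, and using the BK inequality, we get
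\[
\Pr\bigl(f(B)\ge(2i+1)u\bigr)\le2^{-i}\,\Pr(f(B)\ge u).
\]
Since $\E f(B)\le C(Tf)(x)$, it follows that $m_j(x):=\E f(B)^j\le C^jj!\,(Tf)(x)$ for $j\ge1$. By \eqref{adm}, $\bar Tm_j\le C^jj!$.

Now expand $\E[|B|f(B)^j]$ as a sum over $z,y_1,\dots,y_j\in B$. Group the $y_i$ according to the vertex at which they branch off the path from $x$ to $z$ in the breadth-first tree. By the BK inequality, an ordered partition of the indices into groups of sizes $j_1,\dots,j_g$ contributes at most $\bar\chi\prod_h\|\bar Tm_{j_h}\|_\infty$. Summing over ordered partitions gives $\E[|B|f(B)^j]\le C^jj!\,\bar\chi$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:crit}]
Lemma~\ref{lem:mom} with $R=n$ gives \eqref{expmom}. Listing the component of $o$ by distance gives $\kappa\ge T^2(o,o)\ge\sum_{0\le j<\chi_c}p_c^{2j}$, so $p_c\le1-c$. Put $a:=mp_c$. Comparison with a branching process gives $a\ge1/2$.

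To bound $a$ from above, we may assume that $m$ is large. Let $\mu$ be uniform on the neighbours of $o$. Let $N_y$ count the open edges $ov$ with $v\leftrightarrow y$ in $G-o$. Then
\[
\sum_y\E N_y\ge a\chi_c\bigl(1-(T\mu)(o)\bigr),\qquad\sum_y\E N_y^2\le a\chi_c+a^2\chi_c\ip\mu{T^2\mu},\qquad\sum_y\Pr(N_y>0)\le\chi_c .
\]
Here $(T\mu)(o)\le\sqrt{\kappa/m}$ and $\ip\mu{T^2\mu}\le\ip\mu{T^3\mu}^{2/3}\ip\mu\mu^{1/3}\le\kappa m^{-1/3}$. So Cauchy--Schwarz gives $a\le8$.

The bound $\chi'(s)\le Cm\chi(s)^2$ is immediate from \eqref{russo}. For the lower bound we follow the method of~\cite{Htri}. Let $A$ be the $s$-cluster of $o$, and let $g(v):=1+s\sum_{b\sim v}\chi_s^A(b)\le C\chi(s)$. Splitting paths at their last visit to $A$ gives $\chi(s)|A|\le\sum_{v\in A}g(v)(T\one_A)(v)$. Mass transport and \eqref{expmom} give $\E\sum_{v\in A}(T\one_A)(v)^2\le C\chi(s)$. By Cauchy--Schwarz and \eqref{russo},
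\[
c\chi(s)^2\le\E\,g(A)=\chi(s)+s(1-s)\chi'(s).
\]
This suffices when $\chi(s)$ exceeds a large constant. Otherwise we use $\chi'(s)\ge m(1-s)^m\ge cm$. Integrating $\chi'/\chi^2$ from $s$ to $p_c$ completes the proof of \eqref{sub}.

For $s\le p$ and $r\ge1$, thinning an open path gives
\begin{equation}\label{thin}
\Pr_p(d(x,y)\le r)\le(p/s)^r\tau_s(x,y).
\end{equation}
With $s=(1-\frac1{2r})p_c$ this yields the first part of \eqref{ball}. A path of length more than $r$ can be cut into three pieces in at least $r^2/2$ ways, so the BK inequality yields the second part. Taking $r=|S|^{1/3}$ gives the bound on $T\one_S$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sup}]
All claims are trivial if $\eps=\eps_0$, so let $p=(1+\eps)p_c$.

For \eqref{trunc} we use a standard exploration bound; compare Dewan and Muirhead~\cite{DM}. Let $k\le\ell^2$ be an integer and let $F:=|\cC(x)|\wedge k$. A search that determines $F$ tests at most $mF$ edges. The sum $M$ of $\one\{e\text{ open}\}-s$ over the tested edges is a stopped martingale under $\Pr_s$. Hence
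\[
\frac{\dx}{\dx s}\E_sF=\frac{\E_s[FM]}{s(1-s)}\le\Bigl(\frac{\E_sF^2\cdot m\E_sF}{s(1-s)}\Bigr)^{1/2}\le\Bigl(\frac{km}{s(1-s)}\Bigr)^{1/2}\E_sF .
\]
Integrating from $(1-k^{-1/2})p_c$ to $p$ and using \eqref{sub}, we get $\E_pF\le C\sqrt k$. Concavity in $k$ extends this to \eqref{trunc}.

Say that $x$ has an \emph{$r$-arm} if some vertex is at open distance exactly $r$ from $x$. Let $\Gamma(r)$ be the maximal probability of this, over all vertices and all subgraphs of $G$. We argue as Kozma and Nachmias~\cite{KN}. If $x$ has a $3r$-arm and $|\cC(x)|<\eta r^2$, then some level between $r$ and $2r$ is nonempty and has at most $\eta r$ vertices. Exploring up to the first such level gives
\[
\Gamma(3r)\le C\eta^{-1/2}/r+\eta r\,\Gamma(r)^2\qquad(r\le\ell,\ 0<\eta\le1).
\]
Take $\eta=C_2^{-4/3}$ with $C_2$ large. By induction, $\Gamma(r)\le C_2/r$ for powers of $3$ up to $\ell$, so $\Gamma(\ell)\le C\eps$.

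If $j\ge2$ vertices of one cluster are at mutual distance more than $2\ell$, then they have $\ell$-arms in disjoint balls. Exploring these balls in turn shows that this has probability at most $\Gamma(\ell)^j$. By \eqref{thin}, the matrix $\Pr_p(d(x,y)\le42\ell)$ is at most $CT$ and has row sums at most $C\ell$. These two facts give \eqref{twopt}.

We turn to \eqref{density}. By \eqref{trunc} we may assume $u\ge36$. Let $\ell\le R\le7\ell$ be an integer. Explore up to a level $j\in(R,2R]$, and average over $j$. With Lemma~\ref{lem:mom} this gives, for every $y$,
\begin{equation}\label{armball}
\begin{split}
&\Pr\bigl(f(B(y,R))>\sqrt u,\ y\text{ has a }3R\text{-arm}\bigr)\\
&\qquad\le\frac{\Gamma(R)}R\,\E\bigl[|B(y,2R)|;\,f(B(y,2R))>\sqrt u\bigr]\le C\eps e^{-c\sqrt u}.
\end{split}
\end{equation}
We split $\cC(x)$ into three parts.

The first part is $B(x,7\ell)$. If $|\cC(x)|\ge\ell^2$, then $x$ has a $21\ell$-arm or $|B(x,21\ell)|\ge\ell^2$. By \eqref{armball} and Lemma~\ref{lem:mom}, the probability that $|\cC(x)|\ge\ell^2$ and $f(B(x,7\ell))>\sqrt u$ is at most $C\eps e^{-c\sqrt u}$.

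The second part consists of the remaining vertices $y$ with $f(B(y,2\ell))>\sqrt u$. For such $y$ the balls $B(y,6\ell)$ and $B(x,\ell)$ are disjoint. Exploring them in this order and using \eqref{armball}, we see that this part has mean weight at most $C\eps^2|f|e^{-c\sqrt u}$. So its weight exceeds $u/3$ with probability at most $C\eps e^{-c\sqrt u}$.

Finally, suppose that the rest of $\cC(x)$ has weight more than $u/3$. From it we choose $j:=\lfloor\sqrt u/6\rfloor$ vertices in turn, at mutual distance more than $2\ell$. Each choice excludes weight at most $\sqrt u$, so the possible $j$-tuples have total product weight at least $(u/6)^j$. All these vertices are also far from $x$. By Markov's inequality, this event has probability at most
\[
\Gamma(\ell)^{j+1}(6|f|/u)^j\le C\eps e^{-j},
\]
since $u\ge C\eps|f|$. Adding the three bounds proves \eqref{density}.
\end{proof}

\end{document}
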